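# The sharp-interface limit of the stochastic Cahn–Hilliard equation at critical noise strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, locally in time, the sharp-interface limit of the periodic Cahn–Hilliard equation in dimensions two and three with additive noise of strength $\varepsilon^\gamma$, for every $\gamma\ge0$. The noise is white in time and smooth in space, and no symmetry is assumed. For $\gamma>0$ the limit is the deterministic Mullins–Sekerka flow. For $\gamma=0$ it is a stochastic Mullins–Sekerka flow, which we also construct. Its Gibbs–Thomson law contains a term missing from the conjectured limit: the signed area between the two one-sided heat fluxes generated by the noise.

## 1. Introduction

On $\mathbb T=\mathbb R^d/\mathbb Z^d$, $d\in\{2,3\}$, consider
$$du=\Delta\mu(u)\,dt+\varepsilon^\gamma\sum_i\sigma_i\,dW_i,\qquad \mu(u)=-\varepsilon\Delta u+\varepsilon^{-1}f(u),\quad f(u)=u^3-u.\tag{1.1}$$
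The $W_i$ are independent Brownian motions, and $\sum_i\|\sigma_i\|_{C^m}^2<\infty$ for all $m$. For well-posedness see [10].

### Previous results

Without noise, Alikakos, Bates and Chen [2] proved convergence to the Mullins–Sekerka (Hele-Shaw) flow as $\varepsilon\to0$. With noise, the following is known, under Neumann boundary conditions.

- Antonopoulou, Blömker and Karali [4] proved convergence to the deterministic flow for $\gamma>23/3$ if $d=2$ and $\gamma>11$ if $d=3$. They conjectured a stochastic limit at $\gamma=1$. Rougher noise, again with large $\gamma$, is treated in [6, 7].
- Yang and Zhu [17] proved subsequential convergence to varifold solutions of the deterministic problem for $\gamma>1/2$, and treated $\gamma\ge1/2$ under radial symmetry. For $\gamma=0$ they identified a stochastic limit under radial symmetry, with noise mollified in time. They conjectured a general stochastic Hele-Shaw problem, for which no existence result was available.
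- Antonopoulou, Baňas, Nürnberg and Prohl [3] proposed a stochastic Mullins–Sekerka limit at $\gamma=0$ on the basis of computations. Cui, Shen, Sheng and Xiang [9] recently observed both the deterministic behaviour at $\gamma=1$ and the random behaviour at $\gamma=0$, and left their analysis open.

For the multidimensional Allen–Cahn equation, the known stochastic limits with additive noise [12, 15, 16] are local in time. They use time-mollified noise and the comparison principle. Equation (1.1) has no comparison principle.

### The result

Let $\Gamma$ be a smooth closed hypersurface dividing $\mathbb T$ into two phases $\Omega^\pm$. Let $\nu$ be the unit normal pointing into $\Omega^+$, let $\kappa=\operatorname{div}\nu$, and let $\chi_\Gamma=\pm1$ on $\Omega^\pm$. The jump $[\,\cdot\,]$ is the trace from $\Omega^+$ minus the trace from $\Omega^-$. With $\Delta_\pm$ the Dirichlet Laplacians of $\Omega^\pm$, define on $\Gamma$
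$$j_i^\pm(s)=\pm\partial_\nu(-\Delta_\pm)^{-1}e^{s\Delta_\pm}\sigma_i,\qquad 
\mathfrak a_\Gamma=\frac14\sum_i\int_0^\infty\big(j_i^-\,\partial_sj_i^+-j_i^+\,\partial_sj_i^-\big)\,ds .$$
Put $S=\sqrt2/3$. The limit problem for the normal velocity $V$ is
$$\Delta v=-\sum_i\sigma_i\circ\dot W_i\ \text{ off }\Gamma_t,\qquad v=-S\kappa+\mathfrak a_{\Gamma_t}\ \text{ on }\Gamma_t,\qquad 2V=-[\partial_\nu v].\tag{1.2}$$
Here $\circ$ denotes Stratonovich integration. The precise meaning of (1.2) is (2.4) below.

Fix a smooth initial interface $\Sigma$, with normal coordinates $(x,y)\mapsto x+y\nu(x)$. Let $\zeta$ be a smooth even cutoff, nonincreasing in $|y|$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Write $\zeta_a=\zeta(y/a)$. Let $\theta(z)=\tanh(z/\sqrt2)$, and let $\theta_1$ be the bounded even solution of $-\theta_1''+f'(\theta)\theta_1=\theta'-S$. It exists because $\int(\theta'-S)\theta'=0$. For a small fixed $c=c(\Sigma)>0$ set
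$$\Theta=\zeta_c\,\theta(y/\varepsilon)+(1-\zeta_c)\operatorname{sgn}y,\qquad \vartheta=\zeta_c\,\theta_1(y/\varepsilon),\qquad u_0^\varepsilon=\Theta+\varepsilon\kappa_\Sigma\vartheta .$$

**Theorem.** *Problem (1.2) with $\Gamma_0=\Sigma$ has a unique local solution. Fix $\gamma\ge0$. Let $\Gamma_t$ be this solution if $\gamma=0$, and the solution with all $\sigma_i=0$ if $\gamma>0$. There are $\delta,C>0$ and an almost surely positive stopping time $T_*\le1$, all independent of $\varepsilon$, with the following properties. If $\gamma>0$, then $T_*$ is deterministic.*

**(a)** *The solution of (1.1) with $u(0)=u_0^\varepsilon$ satisfies*
$$\mathbb P\Big(\sup_{t\le T_*}\|u(t)-\chi_{\Gamma_t}\|_{L^2}>\varepsilon^\delta\Big)\le C\varepsilon^\delta .$$

**(b)** *Let $u$ be any adapted, $H^1$-continuous process that solves (1.1) with $\mu(u)$ replaced by $\mu(u)+\mathsf e$. Suppose $\|u(0)-u_0^\varepsilon\|_{H^{-1}}\le\varepsilon^{30}$, and $\int_0^1\|\mathsf e\|_{H^{-1}}^2dt<\varepsilon^{60}$ with probability at least $1-\varepsilon$. Then the same bound holds with $H^{-1}$ in place of $L^2$.*

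**(c)** *There are $\Sigma$ and a single smooth mean-zero $\sigma_1$ for which $\mathfrak a$ contributes a nonzero drift.*

Thus the critical exponent is $\gamma=0$. The stochastic Hele-Shaw problem of [3, 17], read in the coordinate-free (Stratonovich) sense, needs the correction $\mathfrak a$. By (b), any time discretization whose consistency error $\mathsf e$ is bounded by $\Delta t^{\alpha}\varepsilon^{-C}$ converges to (1.2) under a polynomial step-size restriction.

The result is local in time and concerns periodic boundary conditions, additive noise and prepared data. We make no claim beyond this setting.

### Method

On the time scale $\varepsilon$, the bulk carries an Ornstein–Uhlenbeck field of size $\sqrt\varepsilon$. The interface velocity is therefore of size $\varepsilon^{-1/2}$, and so is the potential in the linearized operator. We argue in three steps.

1. In §§3–4 we construct a high-order approximate solution by defect correction, around an interface with frequencies bounded by a small power of $1/\varepsilon$.
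2. In §5 we average the mass balance of this interface.
3. In §6 we prove stability. A corrector removes the large potential, and a small feedback in the interface velocity controls the low modes.

We use the layer decomposition of Chen [8] and the $H^{-1}$ error estimate of [2]. The feedback is in the spirit of nudging [5]. Drifts and area terms produced by fast relaxation appear in finite dimensions in [11, 14].

We suppress the index $i$. Norms of expressions linear in $\sigma$ are $\ell^2$-sums over $i$, and quadratic expressions are summed over $i$.

## 2. Geometry and the limit equation

### Coordinates

From now on $\Omega^\pm$ are the phases of $\Sigma$. For a small function $h$ on $\Sigma$, put $X_h=x+y_h(x)\nu(x)$. Here $y_h$ is defined by requiring that the Jacobian of the normal coordinates have integral $h(x)$ over $[0,y_h(x)]$.

Let $\Gamma_h=X_h(\Sigma)$. Denote its phases, normal, curvature and area element by $\Omega_h^\pm$, $\nu_h$, $\kappa_h$ and $A=A_h$. A variation $\dot h$ moves $X_h$ by $(\dot h/A)\nu_h+\dot h\,DX_h\mathsf t_h$, where $\mathsf t_h$ is a vector field on $\Sigma$ depending smoothly on $(h,\nabla h)$.

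Define a diffeomorphism and two metrics on $\mathbb T$ by
$$\Phi_h=\mathrm{id}+\zeta_{4c}\,(X_h+y\nu_h-x-y\nu),\qquad g=\Phi_h^*g_{\rm eucl},$$
$$g_0=\zeta_{4c}(dy^2+g_\Sigma)+(1-\zeta_{4c})g_{\rm eucl}.$$
On $|y|\le4c$, the coordinate $y$ is the signed $g$-distance to $\Sigma$. Hence
$$\Delta_g=\partial_y^2+\tilde\kappa\,\partial_y+\Delta_y,\qquad\tilde\kappa(x,0)=\kappa_h(x),\tag{2.1}$$
with $\Delta_y$ tangential. The density $\mathcal J=d\mathrm{vol}_g/d\mathrm{vol}_{g_0}$ equals $A$ on $\Sigma$ and $1$ for $|y|\ge8c$. If $h$ is small enough, $\nabla\mathcal J$ is bounded independently of $c$.

Choose finitely many vector fields $Y_j$ spanning $T\Sigma$. The *conormal fields* $X$ are $\zeta_{4c}Y_j$ and $(1-\zeta_{2c})\partial_1,\dots,(1-\zeta_{2c})\partial_d$. They annihilate $\Theta$ and span all directions on $|y|\ge4c$. The *level $m$* version of a norm is $\sum_{|\alpha|\le m}\|X^\alpha\,\cdot\,\|$, and $L^2_m$ is the level $m$ version of $L^2$.

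For a differential operator $P$, the commutator $[X^\alpha,P]$ is a sum of terms $P'X^{\alpha'}$, with $|\alpha'|<|\alpha|$ and $P'$ of order at most that of $P$. Coercive estimates therefore extend to level $m$ by induction, using difference quotients along the flows of the $X$. We call this *commutation*.

By (2.1), the difference of any two of the Laplacians $\Delta_g,\Delta_{g_0}$ is a first-order operator plus a combination of products $XX'$.

### Boundary operators

Let $\mathcal H\psi$ be the harmonic extension of $\psi\circ X_h^{-1}$ to $\mathbb T\setminus\Gamma_h$. Define
$$\int_\Sigma\psi'N_h^\pm\psi=\int_{\Omega_h^\pm}\nabla\mathcal H\psi'\cdot\nabla\mathcal H\psi,\qquad \int_\Sigma b_h^\pm[\phi]\,\psi=\int_{\Omega_h^\pm}\phi\,\mathcal H\psi .$$
Put $J^\pm(s)=b_h^\pm[e^{2s\Delta_\pm}\sigma]=A\,j^\pm(2s)$. The symbols $N_h,b_h,J$ denote sums over both signs.

The variation of $\mathcal H\psi$ in direction $\dot h$ is harmonic in $\Omega^\pm_h$, with boundary values $\pm\dot hA^{-2}N_h^\pm\psi-\dot h\,\mathsf t_h\cdot\nabla\psi$. Hence, for fixed $\phi\in H^1(\mathbb T)$,
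$$D_hb_h[\phi]\,\dot h=\sum_\pm T_h^\pm\big(\dot h\,b_h^\pm[\phi]\big),\qquad T_h^\pm\psi:=\pm N_h^\pm(A^{-2}\psi)+\operatorname{div}_\Sigma(\psi\,\mathsf t_h).\tag{2.2}$$

**Lemma 1.** *Let $m\ge10$ be an integer. On a small ball in $H^{m+1}(\Sigma)$, the following maps are smooth with bounded first derivatives:*

- $h\mapsto N_h^\pm\in L(H^\alpha,H^{\alpha-1})$, *for* $3\le\alpha\le m+1$;
- $h\mapsto b_h^\pm[\sigma]\in H^m$;
- $h\mapsto (J^\pm)'$, *in the norm* $\sup_s s^{3/4}e^{c_0s}\|\cdot(s)\|_{H^{m-1/2}}$, *for some* $c_0>0$.

*If $h$ is small in $H^{m+5}$ and $\sigma$ is replaced by any $\phi$, the last norm is at most $C\|\phi\circ\Phi_h\|_{L^2_m}$.*

*Proof.* Extend $X_h-\mathrm{id}$ linearly into $H^{m+3/2}(\Omega^\pm)$ and pull back the Dirichlet problems. Their coefficients depend smoothly on $h$ in the algebra $H^{m+1/2}(\Omega^\pm)$. Elliptic regularity at $h=0$, a Neumann series and the trace theorem give the first two claims.

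For the third, pull back by $\mathrm{id}+\zeta_{4c}(X_h-\mathrm{id})$. The coefficients are smooth functions of $(x,y,h,\nabla h)$, so they are multipliers on $L^2_m$. At $h=0$, the Dirichlet problem $(\lambda-2\Delta)z=\phi+\operatorname{div}Q$ satisfies
$$|\lambda|^{1/2}\|z\|_{L^2_m}+\|\nabla z\|_{L^2_m}\lesssim|\lambda|^{-1/2}\|\phi\|_{L^2_m}+\|Q\|_{L^2_m}$$
on a sectorial contour in $\operatorname{Re}\lambda<0$. This is the energy estimate followed by commutation. A Neumann series, uniform in $\lambda$, extends it to small $h$.

The flux $Q$ of the resolvent applied to $\sigma$ thus has $\|Q\|_{L^2_m}\lesssim|\lambda|^{-1/2}$ and $\|\operatorname{div}Q\|_{L^2_m}\lesssim1$. Differentiating $\|\zeta_cQ^y(\cdot,y)\|^2_{H^{m-1/2}}$ in $y$ gives
$$\|Q\cdot\nu\|_{H^{m-1/2}(\Sigma)}^2\lesssim\|Q\|_{L^2_m}\big(\|Q\|_{L^2_m}+\|\operatorname{div}Q\|_{L^2_m}\big)\lesssim|\lambda|^{-1/2}.$$
Since $(J^\pm)'=\mp2A\,\partial_\nu e^{2s\Delta_\pm}\sigma$, the contour integral gives the claim. The same proof with $\Phi_h$ gives the last sentence. ∎

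### The limit equation

Testing (1.2) with $\mathcal H\psi$ gives
$$2\,dh=N_h(-S\kappa_h+\mathfrak a)\,dt-b_h[\sigma]\circ dW.\tag{2.3}$$
By (2.2), the Itô correction in (2.3) is $\frac14\sum_\pm T_h^\pm(b_h[\sigma]b_h^\pm[\sigma])$. Integration by parts gives
$$\int_0^\infty J'J^\pm\,ds=-\tfrac12b_h[\sigma]b_h^\pm[\sigma]\mp2A^2\mathfrak a ,$$
and $(T_h^+-T_h^-)(A^2\mathfrak a)=N_h\mathfrak a$. So the Itô form of (2.3) is
$$dh=\mathfrak F(h)\,dt-\tfrac12b_h[\sigma]\,dW,\qquad \mathfrak F(h)=-\tfrac S2N_h\kappa_h-\tfrac14\sum_\pm T_h^\pm\int_0^\infty J'J^\pm ds .\tag{2.4}$$

Let $P_K$ be the spectral projection of $\sqrt{-\Delta_\Sigma}$ onto $[0,K]$. Define $\mathfrak F_K$ by replacing $J'$ with $P_KJ'$, so that $\mathfrak F_\infty=\mathfrak F$.

The curvature is quasilinear in $h$, with principal part $-\Delta_\Sigma$ at $h=0$. The Dirichlet-to-Neumann operator $N_0$ is a classical pseudodifferential operator with principal symbol $2|\xi|$. By Lemma 1 we can therefore write
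$$\mathfrak F_K(h)=-\mathfrak A(h)h+\mathfrak f_K(h),\qquad\mathfrak A(0)=S(1-\Delta_\Sigma)^{3/2}.\tag{2.5}$$
Here $\mathfrak A$ and $\mathfrak f_K$ are Lipschitz on a ball of $H^{m+1}$, uniformly in $K$, with values in $L(H^{m+3/2},H^{m-3/2})$ and $H^{m-3/2}$ respectively.

We use the following special case of [1, Theorem 4.5]; see also [13]. Let $\mathfrak A(0)$ be positive, invertible and self-adjoint on a Hilbert space $E_0$, with domain $E_1$, and let $p>2$. Let $\mathfrak A,\mathfrak f,\mathfrak b$ be Lipschitz from $E_{\rm tr}=(E_0,E_1)_{1-1/p,p}$ into $L(E_1,E_0)$, $E_0$ and $\ell^2([E_0,E_1]_{1/2})$ respectively. Then
$$dh+\mathfrak A(h)h\,dt=\mathfrak f(h)\,dt+\mathfrak b(h)\,dW,\qquad h(0)=0,$$
has a unique local solution in $C(E_{\rm tr})\cap L^p(E_1)$, with almost surely positive lifetime.

Take $E_0=H^{m-3/2}$, $E_1=H^{m+3/2}$ and $p>6$, so that $E_{\rm tr}\subset H^{m+1}$. Extend the coefficients by radial retraction onto the ball. This proves local existence and uniqueness for (2.4), for every $m\ge10$.

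### Proof of (c)

Let $\Omega^+=\{0<x_d<1/2\}$. Take the mean-zero function
$$\sigma=\sin4\pi x_d\ \text{ on }\Omega^+,\qquad\sigma=\sin2\pi x_d-3\sin6\pi x_d\ \text{ on }\Omega^-.$$
On the two components of $\Sigma$,
$$j^+=\pm\frac{e^{-16\pi^2s}}{4\pi},\qquad j^-=\frac{e^{-36\pi^2s}-e^{-4\pi^2s}}{2\pi},\qquad\text{so}\qquad\mathfrak a=\pm\frac{2}{65\pi^2}.$$
For functions of $x_d$ alone, the proof of Lemma 1 shows that $\mathfrak a$ is continuous in $\sigma\in L^2$. So $\mathfrak a$ remains nonconstant for a smooth mean-zero approximation of $\sigma$. The kernel of $N_0$ consists of the constants, hence $N_0\mathfrak a\ne0$. ∎

## 3. The approximate profile

Absorb $\varepsilon^\gamma$ into $\sigma$. Use the fast time $s=t/\varepsilon$ and the Brownian motion $B(s)=\varepsilon^{-1/2}W(\varepsilon s)$.

### Conventions

We write $a\prec b$, or $a=O(b)$, if for all $\varsigma,N>0$ the bound $|a|\le\varepsilon^{-\varsigma}b$ holds at all times considered, outside an event of probability $C_{\varsigma,N}\varepsilon^N$.

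Stochastic integrals are always estimated in the same way. We stop when an assumed $\prec$ bound fails, apply the Burkholder–Davis–Gundy (BDG) inequality at fixed times and points, and take a union bound over a grid of polynomial size. Kolmogorov's criterion passes from the grid to all times and points, because the integrands have spare regularity with bounds polynomial in $1/\varepsilon$.

Let $\ell$ be a large integer and $\eta>0$ a small constant, both chosen in §4. In this section $h$ is any adapted $C^1$ path, defined up to a stopping time, with $h(0)=0$ and $\|h\|_{H^{\ell+2}}\le2\eta$.

**Derivative count.** In §§3–5, norms of pulled-back functions are taken at a conormal level $m$, and $|\cdot|$ is the $H^m(\Sigma)$ norm. An estimate may lower $m$ by an absolute constant. We make a fixed finite number of estimates, so all of them hold at level $m=\ell-L$, with **$L$ independent of $\ell$**. We omit $m$ from the notation.

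We assume
$$|\partial_sh|\prec D,\qquad\text{where }D\text{ is deterministic and }\varepsilon^{1/2}\le D\le\varepsilon^{0.49}.$$

Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mathrm{vol}_{g_0})$. With $\varrho=\min(|y|,c)+\varepsilon$, set
$$\|p\|_+=\|\nabla p\|+\|p/\varrho\|,\qquad [\![p]\!]=\|p\|_++\varepsilon\|p\|_{H^2}+\varepsilon^2\|p\|_{H^3}.$$
Let $\|\cdot\|_-$ be the norm dual to $\|\cdot\|_+$ at level $0$, extended to level $m$ as usual. Sobolev embedding in $x$ and in $y$ gives
$$\|p\|_\infty\lesssim\|p\|_+,\qquad\|pp'\|_+\lesssim\|p\|_+\|p'\|_+,\qquad\|\Theta p\|_+\lesssim\|p\|_+,\qquad\big|p|_\Sigma\big|\lesssim\varepsilon^{1/2}\|p\|_+ .\tag{3.1}$$

### The equation for the profile

We seek $u_A=(\Theta+\sqrt\varepsilon\,r)\circ\Phi_h^{-1}$. Then $\sqrt\varepsilon\,\mu(u_A)\circ\Phi_h$ equals
$$w(r)=\varepsilon^{-1/2}\big(-\varepsilon^2\Delta_g\Theta+f(\Theta)\big)+\big(-\varepsilon^2\Delta_g+f'(\Theta)\big)r+3\sqrt\varepsilon\,\Theta r^2+\varepsilon r^3 .$$
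Put $\beta=(D\Phi_h)^{-1}\partial_s\Phi_h$ and $\Theta'=\partial_y\Theta\ge0$. On the support of $\Theta'$ we have $\beta^y=\partial_sh/A$. So $u_A$ would solve (1.1) exactly if
$$dr=\big(\Delta_gw(r)+\beta\cdot\nabla r+v\Theta'\big)ds+\sigma\circ\Phi_h\,dB,\qquad \sqrt\varepsilon\,Av=\partial_sh .\tag{3.2}$$
In this section we solve the first equation to high accuracy, treating $v=v(s,x)$ as an unknown.

### The layer operator

Let $\mathcal L=-\varepsilon^2\Delta_{g_0}+f'(\Theta)$, and define the fibrewise projections
$$\Pi p=\Theta'\,\frac{\int p\,\Theta'dy}{\int\Theta'^2dy},\qquad\Pi^\perp=1-\Pi .$$
They commute with the conormal fields. They are bounded, uniformly in $\varepsilon$, for $\|\cdot\|_+$ and for $\|\cdot\|+\varepsilon\|\nabla\cdot\|$. The operator $\Pi\mathcal L\Pi^\perp$ is exponentially small, because $(-\varepsilon^2\partial_y^2+f'(\Theta))\Theta'$ is exponentially small and $\Pi$ commutes with $\Delta_\Sigma$.

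**Lemma 2.** *Let $\Pi p=0$ and $q=\Pi^\perp\mathcal Lp$. At level $0$,*
$$\langle\mathcal Lp,p\rangle\asymp\|p\|^2+\varepsilon^2\|\nabla p\|^2,\qquad\|q\|_++[\![p]\!]\lesssim\|\nabla q\|,\qquad-\langle\Delta_gq,q\rangle\gtrsim\|\nabla q\|^2 .$$
*The first estimate also holds for the metric $g$ and its volume.*

*Proof.* The operator $-\partial_z^2+f'(\theta)$ on $\mathbb R$ has spectrum $\{0,3/2\}\cup[2,\infty)$ and kernel spanned by $\theta'$. Use this on each fibre and use $f'(\Theta)\approx2$ away from $\Sigma$. A fixed partition of unity costs $C\varepsilon^2\|p\|^2$. For the metric $g$, apply the same argument to $\sqrt{\mathcal J}p$, whose $\Pi$-component has norm at most $C\varepsilon\|p\|$.

On each fibre $\int q\Theta'dy=0$, so $|q(x,0)|\lesssim\varepsilon^{1/2}\|\partial_yq(x,\cdot)\|$. The Hardy and Poincaré inequalities give $\|q\|_+\lesssim\|\nabla q\|$. Next,
$$\Pi^\perp\mathcal L(p-q/2)=\tfrac12\Pi^\perp\big(\varepsilon^2\Delta_{g_0}q+(2-f'(\Theta))q\big),\qquad|2-f'(\Theta)|\lesssim\varepsilon/\varrho .$$
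Testing with $p-q/2$ gives $\|p-q/2\|+\varepsilon\|\nabla(p-q/2)\|\lesssim\varepsilon\|\nabla q\|$. Hence $\|p\|_+\lesssim\|\nabla q\|$. It follows that
$$\varepsilon^2\Delta_{g_0}p=(f'(\Theta)-2)p+(2p-q)-\Pi\mathcal Lp$$
has $L^2$ norm $\lesssim\varepsilon\|\nabla q\|$ and $H^1$ norm $\lesssim\|\nabla q\|$. This bounds $[\![p]\!]$.

Finally, $-\langle\Delta_gq,q\rangle=\int|\nabla q|_g^2-\int q\,g(\nabla\log\mathcal J,\nabla q)$. The last integrand is supported in $|y|\le8c$, and $q$ has a zero on each fibre. That term is therefore at most $Cc\|\nabla q\|^2$. We fix $c$ so small that it can be absorbed. ∎

For each integer $n\ge0$, let $\Delta_n$ and $\sigma_n$ be $\Delta_g$ and $\sigma\circ\Phi_h$ frozen at $s=n$. Write $1_n=1_{[n,n+1)}(s)$. Define the delayed average
$$\mathsf Mk(s)=\frac1\tau\int_{s-2\tau}^{s-\tau}k,\qquad\tau=\varepsilon^{7/4},$$
where processes are extended by zero to negative times.

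**Lemma 3.** *Let $F,G$ be adapted, and suppose that for a deterministic $E$*
$$\|F\|_-+\varepsilon^{10}\|F\|+\|G\|+\varepsilon\|G\|_{H^1}+\varepsilon^2\|G\|_{H^2}\prec E.\tag{3.3}$$
*There are adapted $p_n$ and $k_n=k_n(s,x)$, vanishing for $s\le n$, such that $\Pi p_n=0$ and*
$$dp_n=(\Delta_nq_n+1_nF)\,ds+1_nG\,dB+\Theta'dk_n,\qquad q_n=\Pi^\perp\mathcal Lp_n .$$
*With $k=\sum k_n$,*
$$\|q_n\|_++[\![p_n]\!]\prec e^{-c_0(s-n)}E,\qquad|\mathsf Mk-k|\prec\varepsilon^{5/4}E .$$

*Proof.* Let $\mathbb H=H^1\cap\ker\Pi$, with inner product $\langle\mathcal Lp,p'\rangle$. Let $\mathbb V=\mathbb H\cap H^3$, with norm $\|\nabla\Pi^\perp\mathcal Lp\|$. By Lemma 2, the operator $\mathcal A_n=-\Pi^\perp\Delta_n\Pi^\perp\mathcal L:\mathbb V\to\mathbb V'$ is bounded and coercive, uniformly in $\varepsilon$. Moreover $\|\Pi^\perp F\|_{\mathbb V'}\lesssim\|F\|_-$.

On a sectorial contour in $\operatorname{Re}\lambda<0$, the resolvent $(\lambda+\mathcal A_n)^{-1}$ maps $\mathbb V'$, $\mathbb H$, $\mathbb V$ into $\mathbb V$ with norms $\lesssim1$, $|\lambda|^{-1/2}$, $|\lambda|^{-1}$. By interpolation, its norms from $L^2$ and from $H^2$ into $\mathbb V$ are at most $\varepsilon^{-C}|\lambda|^{-1/4}$ and $\varepsilon^{-C}|\lambda|^{-3/4}$.

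Iterated commutators of $\mathcal A_n$ with conormal fields are uniformly bounded from $\mathbb V$ to $\mathbb V'$, because $\|\varepsilon^2\nabla^2p\|_+\lesssim[\![p]\!]$. So these bounds hold at level $m$. Contour integration gives
$$\|e^{-s\mathcal A_n}\Pi^\perp F\|_{\mathbb V}\prec e^{-c_0s}\min(s^{-1},\varepsilon^{-C}s^{-3/4})E,$$
$$\|e^{-s\mathcal A_n}\Pi^\perp G\|_{\mathbb V}\prec e^{-c_0s}\min(s^{-1/2},\varepsilon^{-C}s^{-1/4})E.$$
Define $p_n$ by Duhamel's formula. The deterministic and stochastic convolutions lose only a power of $|\log\varepsilon|$, which proves the first bound.

Define $\Theta'dk_n$ as minus the $\Pi$-component of the other terms. Since $\int\Theta'^2\asymp\varepsilon^{-1}$ and $\|\varepsilon\Theta'\|_+\lesssim\varepsilon^{-1/2}$, the process $k$ has drift $O(\varepsilon^{-1/2}E)$ and diffusion coefficient $O(\varepsilon^{1/2}E)$. Hence $|\mathsf Mk-k|\prec(\tau\varepsilon^{-1/2}+\tau^{1/2}\varepsilon^{1/2})E\lesssim\varepsilon^{5/4}E$. ∎

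### The fast bulk field

Let $\bar\zeta=1-\zeta_\varepsilon$. Using the Dirichlet semigroups on $\Omega^\pm$, define for $s\ge n$
$$Z_n(s)=\int_n^{s\wedge(n+1)}e^{2(s-s')\Delta_n}\bar\zeta\sigma_n\,dB(s'),\qquad Z=\sum_{n\le s}Z_n .$$

**Lemma 4.** *We have*
$$\|\nabla Z_n\|_\infty+\sum_{j=2}^4\varepsilon^{j-3/2}\|Z_n\|_{H^j(\Omega^\pm)}\prec e^{-c_0(s-n)}.$$

*Proof.* By commutation, the Dirichlet semigroup is analytic and exponentially stable on $L^2_m$, with the usual elliptic regularity. Let $z(s)=e^{2s\Delta_n}\bar\zeta\sigma_n$. For $s\le c^2$ put $a=\max(\varepsilon,\sqrt s)$. Then
$$z(s)-(1-\zeta_a)\sigma_n=(e^{2s\Delta_n}-1)(1-\zeta_a)\sigma_n+e^{2s\Delta_n}(\zeta_a-\zeta_\varepsilon)\sigma_n$$
has $L^2$ norm $\lesssim a^{1/2}$ and $H^4$ norm $\lesssim a^{-7/2}$. By interpolation, $\|z\|_{H^j}\lesssim a^{1/2-j}$ for $1\le j\le4$. Therefore $\|\nabla z\|_\infty\lesssim(\|z\|_{H^1}\|z\|_{H^2})^{1/2}\lesssim a^{-1}$. For $s\ge c^2$ all these norms decay exponentially. Square, integrate in $s$, and apply BDG. ∎

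In particular $|Z|\prec|y|$ pointwise near $\Sigma$. As distributions on $\mathbb T$,
$$dZ=\Big(2\sum_n\Delta_nZ_n-2[\partial_yZ]\,\delta_\Sigma\Big)ds+\bar\zeta\sigma_{\lfloor s\rfloor}dB.\tag{3.4}$$

### Defect correction

**Proposition 5.** *There are adapted $r,v,F$, with $r(0)=\sqrt\varepsilon\,\kappa_\Sigma\vartheta$, such that*
$$dr=\big(\Delta_gw+\beta\cdot\nabla r+v\Theta'-F\big)ds+\sigma\circ\Phi_h\,dB,\qquad w=w(r),\qquad\|F\|_{H^{-1}}\prec\varepsilon^{35}.\tag{3.5}$$
*They do not depend on $D$. The process $v$ is continuous, and $v(s)$ depends only on $h$ and $B$ up to time $s-\tau$. Moreover,*
$$\|r\|_+\prec1,\qquad\|r-Z\|\prec\varepsilon^{-1/4}D,\qquad\|w-2Z+\sqrt\varepsilon S\kappa_h\zeta_c\|_+\prec D,\tag{3.6}$$
$$\big|v+\mathsf M[\partial_yZ]\big|\prec\varepsilon^{-7/16}D.\tag{3.7}$$

*Proof. Step 1: the first approximation.* Take $r_0=\bar\zeta Z+\sqrt\varepsilon\,\kappa_h\vartheta$ and $v_0=0$. Then $[\![r_0]\!]\prec1$.

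Up to exponentially small terms, the first term of $w(r_0)$ is $-\varepsilon^{3/2}\tilde\kappa\Theta'$. Also $(-\varepsilon^2\partial_y^2+f'(\Theta))\vartheta=\varepsilon\Theta'-S\zeta_c+O(\varepsilon^2)$. Since $|\tilde\kappa-\kappa_h|\lesssim|y|$, the first term and the linear contribution of $\sqrt\varepsilon\kappa_h\vartheta$ add up to $-\sqrt\varepsilon S\kappa_h\zeta_c$, with an error $O(\varepsilon)$ in $\|\cdot\|_+$.

By Lemma 4, both $(f'(\Theta)\bar\zeta-2)Z$ and $\varepsilon^2\Delta_g(\bar\zeta Z)$ are $O(\sqrt\varepsilon)$ in $\|\cdot\|_+$. By (3.1), so are the nonlinear terms. Thus
$$\|w(r_0)-2Z+\sqrt\varepsilon S\kappa_h\zeta_c\|_+\prec\sqrt\varepsilon .$$

By (3.4), the drift defect of $r_0$ in (3.5) is
$$F_0=\Delta_g(w(r_0)-2Z)+2\sum_n(\Delta_g-\Delta_n)Z_n+\beta\cdot\nabla r_0-\sqrt\varepsilon\,\partial_s\kappa_h\vartheta+2[\partial_yZ]\delta_\Sigma+2\zeta_\varepsilon\sum_n\{\Delta_nZ_n\},$$
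where braces mean that the Laplacian is taken separately in each phase. The first four terms are $O(D)$ in $H^{-1}$. The last two are $O(\sqrt\varepsilon)$ in $\|\cdot\|_-$, by (3.1) and Lemma 4. Since $r_0$ is smooth across $\Sigma$, Lemma 4 also gives $\|F_0\|\prec\varepsilon^{-3}$.

The noise defect is $G_0=\sigma\circ\Phi_h-\bar\zeta^2\sigma_{\lfloor s\rfloor}$. Hence $(F_0,G_0)$ satisfies (3.3) with $E=D$.

*Step 2: iteration.* Suppose $[\![r_j]\!]\prec1$ and the defect of $(r_j,v_j)$ satisfies (3.3) with some $E\le D$. Apply Lemma 3 and set
$$p=\sum p_n+(\mathsf Mk-k)\Theta',\qquad q=\sum q_n,\qquad r_{j+1}=r_j+p,\qquad v_{j+1}=v_j+\partial_s\mathsf Mk .$$
Since $[\![\Theta']\!]\lesssim\varepsilon^{-3/2}$, we have $[\![p]\!]\prec\varepsilon^{-1/4}E$. The new noise defect is zero. The new drift defect is
$$F_{j+1}=\Delta_g\tilde w+\beta\cdot\nabla p+\sum_n(\Delta_g-\Delta_n)q_n,\qquad\tilde w=w(r_j+p)-w(r_j)-q .$$
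Up to exponentially small terms,
$$\tilde w=-\varepsilon^2(\Delta_g-\Delta_{g_0})p-\varepsilon^2\Theta'\Delta_\Sigma(\mathsf Mk-k)+3\sqrt\varepsilon\,\Theta(2r_j+p)p+\varepsilon(3r_j^2+3r_jp+p^2)p .$$
The differences of Laplacians contain at most one derivative that is not conormal. Hence $\|\tilde w\|_+\prec\varepsilon^{1/4}E$ and $\|\tilde w\|_{H^2}\prec\varepsilon^{-4}E$. The other two terms of $F_{j+1}$ are $O(D\varepsilon^{-1/4}E)$ in $L^2$.

So $F_{j+1}$ satisfies (3.3) with $\varepsilon^{1/5}E$ in place of $E$. We stop after $200$ steps. This gives (3.5) and (3.6).

*Step 3: the velocity.* Now let $k$ be the sum of the multipliers from all steps, so that
$$v(s)=\tau^{-1}\big(k(s-\tau)-k(s-2\tau)\big).$$
Put $\tilde r=r-(\mathsf Mk-k)\Theta'-Z-\sqrt\varepsilon\kappa_h\vartheta$. This is $-\zeta_\varepsilon Z$ plus the sum of all the $p_n$, so $\|\tilde r\|_+\prec D$. By (3.4)–(3.6),
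$$d\tilde r=\tilde F\,ds+\tilde G\,dB+\Theta'dk+2[\partial_yZ]\delta_\Sigma\,ds,\qquad\|\tilde F\|_{H^{-1}}+\|\tilde G\|\prec D .$$
Integrate in $y$ against $\zeta_{\sqrt\tau}$. The contributions of $\tilde r$, $\tilde F$, $\tilde G$ are $O(\tau^{3/4}D)$, $O(\tau^{-1/4}D)$, $O(\tau^{1/4}D)$ respectively. Since $\sqrt\tau=\varepsilon^{7/8}$, the integral $\int\Theta'\zeta_{\sqrt\tau}\,dy$ equals $2$ up to an error smaller than any power of $\varepsilon$.

Now integrate over $[s-2\tau,s-\tau]$ and divide by $2\tau$. Each error is $O(\tau^{-1/4}D)$, which is (3.7). ∎

## 4. The motion of the approximate interface

### Parameters

Let $\delta_0=1/16$ if $\gamma=0$, and $\delta_0=\min(\gamma,1/16)$ otherwise. Put $K=\varepsilon^{-\delta_0/(20(L+2))}$. Then choose $\ell\ge L+10$ so large that $K^{L-\ell}\le\varepsilon^{40}$, and set
$$K_0=\varepsilon^{-1/\ell}\le K,\qquad K_1=\varepsilon^{-1/3}.$$
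Choose $\eta$ small enough for Lemmas 1 and 2 at all levels up to $2\ell$, and for Proposition 7 below.

Let $\bar h$ solve (2.4) with $m=2\ell$, taking $\sigma=0$ there if $\gamma>0$. Let $T_*\le1$ be a positive stopping time up to which $\bar h$ exists and $\|\bar h\|_{H^{2\ell+1}}\le\eta$.

### Interface modes

On the Euclidean torus put $\langle\phi,\phi'\rangle_{-1}=\int\phi\,\mathcal G\phi'$. Here $\mathcal G=(-\Delta)^{-1}$ on mean-zero functions, and $\mathcal G1=1$. For a function $b$ on $\Sigma$, let $\mathcal Sb=(b\,\Theta'/A)\circ\Phi_h^{-1}$, so that
$$\int(\mathcal Sb)\,\psi=\iint b\,\Theta'\,(\mathcal J/A)\;\psi\circ\Phi_h\,dy\,dx.\tag{4.1}$$
We claim that
$$\|\mathcal Sb\|_{-1}\lesssim\|b\|_{H^{-1/2}},\qquad\text{with the reverse bound for }b\in\operatorname{ran}P_{K_1}.\tag{4.2}$$
The upper bound follows from (4.1) and the trace theorem. For the lower bound, $\mathcal Sb$ differs in $H^{-1}$ from the surface measure $2(b/A)\delta_{\Gamma_h}$ by at most $C\sqrt\varepsilon\|b\|_{L^2}$, and $\varepsilon K_1\to0$.

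Let $Q$ be the $\langle\cdot,\cdot\rangle_{-1}$-orthogonal projection onto the mean-zero elements of $\mathcal S(\operatorname{ran}P_{K_0})$.

### Definition of $h$

Let $u$ be as in part (b) of the Theorem. With $r,v,u_A$ given by Proposition 5, define $h\in\operatorname{ran}P_K$ and $\varphi\in\operatorname{ran}P_{K_0}$ by $h(0)=0$ and
$$\partial_sh=\sqrt\varepsilon\,P_K(A_hv)+\varepsilon\varphi,\qquad\mathcal S\varphi=-K_0Q\big(u(t)-u_A(t^-)\big),\qquad t^-=(t-\varepsilon^{100})^+ .\tag{4.3}$$
On each successive $t$-interval of length $\varepsilon^{100}$, both $v$ and $u_A(t^-)$ are already known. There (4.3) is an ordinary differential equation with a locally Lipschitz right side. So the construction is well defined and adapted.

We stop at the first time $\mathsf T\le T_*$ at which $t=T_*$ or one of the following holds:
$$\|h\|_{H^{\ell+2}}=2\eta,\qquad\|\partial_sh\|_{H^\ell}=\varepsilon^{0.49},\qquad\|u(t)-u_A(t^-)\|_{-1}=\varepsilon^{10}.\tag{4.4}$$
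After $\mathsf T$ we freeze $h$. All estimates below are for $t\le\mathsf T$.

By (4.2), $\|\varphi\|_{H^\ell}\lesssim K_0^{\ell+3/2}\varepsilon^{10}\le\varepsilon^8$. Proposition 5 with $D=\varepsilon^{0.49}$ gives $|v|\prec1$, because $0.49>7/16$. Therefore
$$|\partial_sh|\prec\varepsilon^{1/2},\qquad\|\partial_sh\|_{H^\ell}\prec K^L\varepsilon^{1/2}\le\varepsilon^{0.495}.\tag{4.5}$$
We apply Proposition 5 a second time. **From now on (3.6) and (3.7) hold with $D=\sqrt\varepsilon$.**

Finally, $\|(1-P_K)(Av)\|_{L^2}\prec K^{L-\ell}\le\varepsilon^{40}$. Comparing (3.5) and (4.3) with (3.2), we obtain
$$du_A=\big(\Delta\mu(u_A)-\mathcal S\varphi+e_1\big)dt+\sigma\,dW,\qquad\|e_1\|_{-1}\prec\varepsilon^{34}.\tag{4.6}$$
In particular $\|u_A(t)-u_A(t^-)\|_{-1}\prec\varepsilon^{50}$.

## 5. Averaging

Write $\mathbf b[F]=b_h[F\circ\Phi_h^{-1}]$, and define $\mathbf b^\pm$ in the same way.

For $F\in H^{-1}$, solve $-\Delta_gz=F$ in $\Omega^\pm$ with $z|_\Sigma=0$. Then $\mathcal J(F+\Delta_gz)=\mathbf b[F]\delta_\Sigma$. By commutation, $|\mathbf b[F]|\lesssim\|F\|_{H^{-1}}$, and the derivative of $\mathbf b$ in $h$ obeys the same bound. We also have
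$$\mathbf b[\Delta_gw]=-N_h(w|_\Sigma),\qquad\mathbf b[v\Theta']=2Av+O(\varepsilon).\tag{5.1}$$
The first identity is Green's formula.

For the second, let $\Xi(y)=\int_{-\infty}^y(\Theta-\operatorname{sgn})$. This function is compactly supported, because $\Theta-\operatorname{sgn}$ is odd. It satisfies $\Xi''=\Theta'-2\delta_\Sigma$, $|\Xi(0)|\lesssim\varepsilon$ and $\|\Xi\|\lesssim\varepsilon^{3/2}$. By (2.1), $v\Xi''=\Delta_g(v\Xi)+O(\varepsilon^{3/2})$ in $H^{-1}$. Now apply the first identity.

**Proposition 6.** *We have*
$$h(t)=\int_0^tP_K\mathfrak F_K(h)\,dt'-\frac12\int_0^tP_Kb_h[\sigma]\,dW+\mathcal R(t),\qquad\|\mathcal R\|_{H^{\ell+2}}\prec\varepsilon^{0.9\delta_0}.$$
*For $\gamma>0$ this holds with $\sigma=0$ on the right.*

*Proof.* By (3.1) and (3.6), $w|_\Sigma=-\sqrt\varepsilon S\kappa_h+O(\varepsilon)$. Differentiating $b_h[\phi]=\mathbf b[\phi\circ\Phi_h]$ and using (2.2) gives
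$$(\partial_s\mathbf b)[r]+\mathbf b[\beta\cdot\nabla r]=\sum_\pm T_h^\pm\big(\partial_sh\;\mathbf b^\pm[r]\big).$$
Apply $\sqrt\varepsilon P_K\mathbf b$ to (3.5), and use (4.3) and (5.1). This gives the mass balance
$$2\,dh-\sqrt\varepsilon\,P_K\,d\mathbf b[r]=-P_K\big(SN_h\kappa_h\,dt+b_h[\sigma]\,dW+\mathcal I\,dt\big)+O(\sqrt\varepsilon)\,dt,\tag{5.2}$$
where $\mathcal I=\sum_\pm T_h^\pm\big(\varepsilon^{-1/2}\partial_sh\;\mathbf b^\pm[r]\big)$. It remains to average $\mathcal I$.

Let $J_n^\pm$ be the functions $J^\pm$ for the interface $h(n)$, with $\sigma_n$ replaced by $\bar\zeta\sigma_n$. Set
$$\xi_n^\pm(s)=\int_n^{s\wedge(n+1)}J_n^\pm(s-s')\,dB,\qquad\xi_n(s)=\frac12\int_n^{s\wedge(n+1)}J_n'(s-s')\,dB=-A_{h(n)}[\partial_yZ_n].$$
These are $O(e^{-c_0(s-n)})$, and their moments obey the same bound up to powers of $|\log\varepsilon|$. By (3.6), (3.7) and (4.5),
$$\varepsilon^{-1/2}\partial_sh=P_K\mathsf M\sum_n\xi_n+O(\varepsilon^{1/16}),\qquad\mathbf b^\pm[r]=\sum_n\xi_n^\pm+O(\varepsilon^{1/4}).$$

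Define
$$I_n=\sum_\pm\ \sum_{\max(n',n'')=n}T^\pm_{h(n)}\int_0^\infty(P_K\mathsf M\xi_{n'})\,\xi^\pm_{n''}\,ds .$$
The exponential decay and (4.5) give
$$\int_0^t\mathcal I\,dt'=\varepsilon\sum_{n\le t/\varepsilon}I_n+O(\varepsilon^{1/16}).$$

Let $\mathcal F_n$ be the $\sigma$-field at fast time $n$. Then $I_n$ is $\mathcal F_{n+1}$-measurable. Its terms with $n'\ne n''$ have conditional mean zero given $\mathcal F_n$. For the remaining term, the Itô isometry gives
$$\mathbb E[I_n\mid\mathcal F_n]=\frac12\sum_\pm T^\pm_{h(n)}\int_0^\infty(P_K\mathsf MJ_n')\,J_n^\pm\,ds .$$
By Lemma 1, $J_n'$ is integrable and $J_n^\pm$ is $\frac14$-Hölder continuous. Removing $\mathsf M$ therefore costs $O(\tau^{1/4})$. Removing the cutoff $\bar\zeta$ costs $O(\sqrt\varepsilon)$, by the last sentence of Lemma 1.

The discrete BDG inequality gives $\varepsilon\sum_{n\le t/\varepsilon}(I_n-\mathbb E[I_n\mid\mathcal F_n])=O(\sqrt\varepsilon)$. By (4.5), the remaining Riemann sum differs from the time integral by $O(\sqrt\varepsilon)$.

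Inserting this in (5.2) proves the formula with $|\mathcal R|\prec\varepsilon^{1/16}$. If $\gamma>0$, all terms containing $\sigma$ are $O(\varepsilon^\gamma)$, and we move them into $\mathcal R$. Finally $\mathcal R\in\operatorname{ran}P_K$, so $\|\mathcal R\|_{H^{\ell+2}}\prec K^{L+2}\varepsilon^{\delta_0}$. ∎

**Proposition 7.** *With probability at least $1-C\varepsilon^{\delta_0/2}$,*
$$\sup_{t\le\mathsf T}\|h-\bar h\|_{H^{\ell+2}}\le\varepsilon^{\delta_0/3}.$$

*Proof.* Put $z=h-\mathcal R-P_K\bar h\in\operatorname{ran}P_K$. Stop when $\|h-\bar h-z\|_{H^{\ell+2}}$ reaches $\varepsilon^{3\delta_0/4}$. By Proposition 6, this has probability smaller than any power of $\varepsilon$.

The regularity of $\bar h$ gives $\|\mathfrak F_K(\bar h)-\mathfrak F(\bar h)\|_{H^{\ell-3/2}}\lesssim K^{-\ell}$. By (2.5) and Lemma 1 with $m=\ell$,
$$\|\mathfrak F_K(h)-\mathfrak F_K(\bar h)+\mathfrak A(0)(h-\bar h)\|_{H^{\ell-3/2}}\lesssim\eta\|h-\bar h\|_{H^{\ell+3/2}}+\|h-\bar h\|_{H^{\ell+1}},$$
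$$\|b_h[\sigma]-b_{\bar h}[\sigma]\|_{H^\ell}\lesssim\|h-\bar h\|_{H^{\ell+1}}.$$
In Itô's formula for $\|z\|_{H^\ell}^2$, the operator $\mathfrak A(0)$ contributes $-2S\|z\|_{H^{\ell+3/2}}^2$. For small $\eta$, interpolation and Young's inequality give
$$d\|z\|_{H^\ell}^2\le C\big(\|z\|_{H^\ell}^2+\varepsilon^{3\delta_0/2}\big)dt+d(\text{local martingale}).$$
The maximal inequality for nonnegative supermartingales yields $\mathbb P(\sup\|z\|_{H^\ell}>\varepsilon^{\delta_0/2})\lesssim\varepsilon^{\delta_0/2}$. Conclude with $\|z\|_{H^{\ell+2}}\lesssim K^2\|z\|_{H^\ell}$. ∎

## 6. Stability

In this section $\langle\cdot,\cdot\rangle$ is the Euclidean pairing, and norms of $R$ carry no conormal derivatives. We identify functions on $\mathbb T$ with their pullbacks by $\Phi_h$.

Let $\mathbb L=-\varepsilon\Delta+\varepsilon^{-1}f'(u_A)$. Decompose any $R\in H^1$ as $R=\mathcal Sa+R^\perp$ with $\Pi R^\perp=0$, and set
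$$\mathfrak D=\|a\|_{H^1}^2+\varepsilon\|\nabla R^\perp\|^2+\varepsilon^{-1}\|R^\perp\|^2,\qquad U=A^{-1}\int\Theta'\,\partial_y\mu(u_A)\,dy .$$
Then $\|R\|_{-1}^2\lesssim\mathfrak D$ and $\|R\|_{H^1}^2\lesssim\varepsilon^{-3}\mathfrak D$.

The function $U$ is the large potential. The next lemma shows that its time integral is of order one.

**Lemma 8.** *With all bounds in $C^2(\Sigma)$, we have $U=O(\varepsilon^{-1/2})$ and*
$$U\,dt=dY+O(1)\,dt+d(\text{local martingale}),\qquad Y=O(\sqrt\varepsilon).$$

*Proof.* By (3.6), $\nabla w$ is the sum of a term $O(1)$ in $L^\infty$ and a term $O(\sqrt\varepsilon)$ in $L^2$. This gives the bound on $U$. It also gives
$$\|(\Theta-\operatorname{sgn})\nabla w\|\prec\sqrt\varepsilon,\qquad\Big\|\Theta'\partial_yw-\Big(\int\Theta'\partial_yw\,dy\Big)\delta_\Sigma\Big\|_{H^{-1}}\prec\sqrt\varepsilon .$$

Multiply (3.5) by $\Theta$ and apply $\mathbf b$. We have $\Theta\Delta_gw=\operatorname{div}_g(\Theta\nabla w)-\Theta'\partial_yw$, and
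$$\mathbf b[\operatorname{div}_g(\operatorname{sgn}\nabla w)]=-(N_h^+-N_h^-)(w|_\Sigma)=O(\sqrt\varepsilon).$$
The term $v\Theta\Theta'=\frac12v\,\partial_y(\Theta^2-1)$ is $O(\sqrt\varepsilon)$ in $H^{-1}$. The terms containing $\partial_sh$ are also $O(\sqrt\varepsilon)$. Hence
$$d\mathbf b[\Theta r]=\Big(-A\int\Theta'\partial_yw\,dy+O(\sqrt\varepsilon)\Big)ds+\mathbf b[\Theta\,\sigma\circ\Phi_h]\,dB .$$
Take $Y=-\sqrt\varepsilon A^{-2}\mathbf b[\Theta r]$, and use $\partial_tA=O(\varepsilon^{-1/2})$. ∎

**Lemma 9.** *There is $c_1>0$ such that, uniformly in $R$ and $b$,*
$$\langle\mathbb LR,R\rangle\ge c_1\mathfrak D+\int_\Sigma Ua^2-O(\|a\|_{L^2}^2),$$
$$|\langle\mathbb LR,\mathcal Sb\rangle|\prec\sqrt{\mathfrak D}\,\big(\|b\|_{H^1}+\varepsilon^{-1/2}\|b\|_{H^{-1/2}}\big),\qquad|\langle\mathbb LR,1\rangle|\prec\varepsilon^{-1/2}\sqrt{\mathfrak D}.$$

*Proof.* Let $\rho=\sqrt\varepsilon\,r$. By (3.6), uniformly in $x$,
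$$\|\partial_y\rho\|_{L^2_y}\prec\sqrt\varepsilon,\qquad|\rho|+|\Delta_y\rho|\prec\sqrt{\varepsilon\varrho}\quad\text{pointwise}.$$
Up to exponentially small terms,
$$\mathbb L\Theta'=-\varepsilon\tilde\kappa\Theta''+\varepsilon^{-1}(6\Theta\rho+3\rho^2)\Theta' .$$
Thus $\|\mathbb L\Theta'\|_{L^2_y}\prec\varepsilon^{-1/2}$. Integrate $\Theta'\Theta''$ by parts and use $|\mathcal J-A|\lesssim|y|$ to get
$$\int\Theta'\,\mathbb L\Theta'\,\mathcal J\,dy=\frac{6A}\varepsilon\int\Theta\Theta'^2\rho\,dy+O(1).$$

On the other hand, again up to exponentially small terms,
$$\mu(u_A)=\varepsilon^{-1}\big(-\varepsilon^2\partial_y^2+f'(\Theta)\big)\rho-\varepsilon\tilde\kappa(\Theta'+\partial_y\rho)-\varepsilon\Delta_y\rho+\varepsilon^{-1}(3\Theta\rho^2+\rho^3),$$
and $(-\varepsilon^2\partial_y^2+f'(\Theta))\Theta''=-6\Theta\Theta'^2$. Integrate the formula for $\mu(u_A)$ against $-\Theta''$. All terms but the first contribute $O(1)$, so $AU=6\varepsilon^{-1}\int\Theta\Theta'^2\rho\,dy+O(1)$.

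Consequently,
$$\langle\mathbb L\mathcal Sa,\mathcal Sb\rangle=\varepsilon\int\Theta'^2\,\nabla\tfrac aA\cdot\nabla\tfrac bA+\int_\Sigma\big(U+O(1)\big)ab .$$
The cross term is
$$\langle\mathbb L\mathcal Sb,R^\perp\rangle=\varepsilon\int\Theta'\,\nabla\tfrac bA\cdot\nabla R^\perp+\int\tfrac bA\,R^\perp\,\mathbb L\Theta' .$$
If the metric is frozen at $y=0$, the first integral vanishes because $\Pi R^\perp=0$. It is therefore bounded by $C\varepsilon\|y\Theta'\|_{L^2_y}\|b\|_{H^1}\|\nabla R^\perp\|\lesssim\varepsilon\|b\|_{H^1}\sqrt{\mathfrak D}$. The second integral is $O(\|b\|_{L^2}\sqrt{\mathfrak D})$.

Lemma 2 and $\|\rho\|_\infty\prec\sqrt\varepsilon$ give $\langle\mathbb LR^\perp,R^\perp\rangle\gtrsim\varepsilon\|\nabla R^\perp\|^2+\varepsilon^{-1}\|R^\perp\|^2$. Since $\varepsilon\int\Theta'^2dy\asymp1$, the first two claims follow. The third follows from $\langle\mathbb L\mathcal Sa,1\rangle=\int\frac aA\mathbb L\Theta'$ and $|\langle\mathbb LR^\perp,1\rangle|\lesssim\varepsilon^{-1}\|R^\perp\|$. ∎

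**Proposition 10.** *With probability at least $1-C\varepsilon$, we have $\sup_{t\le\mathsf T}\|u-u_A\|_{-1}\le\varepsilon^{11}$.*

*Proof. Step 1: the error equation.* Since $\mathcal S\varphi$ has mean zero, (4.6) shows that the mean of $u-u_A$ is $O(\varepsilon^{30})$. Let $R$ be $u-u_A$ minus its mean. By (4.4), $\|R\|_{-1}\lesssim\varepsilon^{10}$. Moreover,
$$\partial_tR=\Delta(\mathbb LR+\mathfrak n)-K_0QR+e_2,\qquad\|e_2\|_{-1}\prec\varepsilon^{34},\tag{6.1}$$
where $\mathfrak n=\varepsilon^{-1}(3u_AR^2+R^3)+\mathsf e+O(\varepsilon^{29}(1+R^2))$.

We have $-3u_AR^3-R^4\le-\frac12R^4+C|R|^{8/3}$. In dimensions $d\le3$,
$$\int|R|^{8/3}\lesssim\|R\|_{H^{1/2}}^{8/3}\lesssim\|R\|_{-1}^{2/3}\|R\|_{H^1}^2\lesssim\varepsilon^{3}\mathfrak D .$$
Therefore
$$-\langle\mathfrak n,R\rangle\le-\tfrac1{4\varepsilon}\|R\|_{L^4}^4+C\varepsilon\mathfrak D+C\varepsilon^{-4}\|\mathsf e\|_{-1}^2+\varepsilon^{28}.\tag{6.2}$$

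*Step 2: a slowly varying amplitude.* Define $\hat a\in\operatorname{ran}P_{K_1}$ by
$$\langle R-\mathcal S\hat a,\mathcal Sb\rangle_{-1}=0\qquad\text{for all }b\in\operatorname{ran}P_{K_1}.\tag{6.3}$$
Since $K_1^{-3}=\varepsilon$, we have $\|R-\mathcal SP_{K_1}a\|_{-1}\lesssim\sqrt{\varepsilon\mathfrak D}$. By (4.2),
$$\|\hat a\|_{H^{-1/2}}\lesssim\|R\|_{-1},\qquad\|\hat a-a\|_{H^{-1/2}}\lesssim\sqrt{\varepsilon\mathfrak D},\qquad\|\hat a\|_{H^1}\lesssim\sqrt{\mathfrak D}.$$
Interpolation gives
$$\omega:=\|a\|_{H^{1/2}}+\|\hat a\|_{H^{1/2}}\lesssim\|R\|_{-1}^{1/3}\mathfrak D^{1/3}+\varepsilon^{1/6}\sqrt{\mathfrak D},\qquad\Big|\int U(a^2-\hat a^2)\Big|\prec\omega\sqrt{\mathfrak D}.\tag{6.4}$$

We claim that
$$\|\partial_t\hat a\|_{H^{-1/2}}\prec\varepsilon^{-1/2}\sqrt{\mathfrak D}+\mathfrak r,\qquad\mathfrak r=\varepsilon^{-4}\big(\|R\|_{L^2}^2+\|R\|_{L^4}^4+\|\mathsf e\|_{-1}\big)+\varepsilon^{25}.\tag{6.5}$$
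Write $\dot{\mathcal S}=\partial_t\mathcal S$ and differentiate (6.3):
$$\langle\mathcal S\partial_t\hat a,\mathcal Sb\rangle_{-1}=\langle\partial_tR,\mathcal Sb\rangle_{-1}-\langle\dot{\mathcal S}\hat a,\mathcal Sb\rangle_{-1}+\langle R-\mathcal S\hat a,\dot{\mathcal S}b\rangle_{-1}.$$
Take $\|b\|_{H^{-1/2}}=1$. Then $\|b\|_{H^1}\lesssim\varepsilon^{-1/2}$ and $\|\mathcal Sb\|_{L^\infty}+\|\mathcal Sb\|_{H^1}\lesssim\varepsilon^{-2}$. By (6.1) and Lemma 9, the first term on the right obeys the bound in (6.5).

For the other two terms, differentiate (4.1) and use (4.5). For $\alpha=\pm\frac12$ this gives
$$|\langle\dot{\mathcal S}b',\psi\rangle|\prec\varepsilon^{-1/2}\|b'\|_{H^{-\alpha}}\operatorname*{ess\,sup}_{|y|\le2c}\|(\psi,\nabla\psi)(\cdot,y)\|_{H^\alpha(\Sigma)}.$$
If $\psi=\mathcal G(\mathcal Sb''+\phi)$, the supremum is at most $C(\|b''\|_{H^\alpha}+\|\phi\|_{L^2})$. Indeed, $\mathcal G\phi\in H^2$. The function $\mathcal G\mathcal Sb''$ is an average, with weight $\Theta'$, of single-layer potentials on parallel surfaces. Such a potential is $H^2$ on each side if its density is in $H^{1/2}$. If the density is in $H^{-1/2}$, the potential is $H^1$ with constant Laplacian on each side, so its gradient has traces in $H^{-1/2}$.

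Use $\alpha=-\frac12$ for the second term. Use $\alpha=\frac12$ and $R-\mathcal S\hat a=\mathcal S(a-\hat a)+R^\perp$ for the third. Both terms are $O(\varepsilon^{-1/2}\sqrt{\mathfrak D})$. Taking $b$ proportional to $\partial_t\hat a$ proves (6.5).

*Step 3: the corrected energy.* Set
$$\mathcal E=\tfrac12\|R\|_{-1}^2+\int_\Sigma Y\hat a^2 .$$
The second term is $O(\sqrt\varepsilon K_1\|R\|_{-1}^2)=O(\varepsilon^{1/6}\|R\|_{-1}^2)$. Hence $\mathcal E\asymp\|R\|_{-1}^2$.

By (6.1) and Lemma 9, the differential of the first term contains $-\int Ua^2\,dt$. By Lemma 8, the differential of the second contains $+\int U\hat a^2\,dt$. These cancel up to the error in (6.4). By (6.5),
$$\Big|\int Y\hat a\,\partial_t\hat a\Big|\prec\sqrt\varepsilon\,\|\hat a\|_{H^{1/2}}\|\partial_t\hat a\|_{H^{-1/2}}\prec\omega\sqrt{\mathfrak D}+\varepsilon^{10}\mathfrak r .$$

Fix $\varsigma=1/(100\ell)$. Stop when one of the finitely many $\prec$ bounds on $h,r,w,U,Y,e_2$ used above fails, with exponents chosen so that the total loss is at most $\varepsilon^{-\varsigma}$. Stop also when $\int\|\mathsf e\|_{-1}^2$ reaches $\varepsilon^{60}$. This additional stopping has probability at most $C\varepsilon$. Using (6.2), we obtain
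$$d\mathcal E\le\Big(-\tfrac{c_1}2\mathfrak D+C\varepsilon^{-\varsigma}\omega\sqrt{\mathfrak D}-K_0\|QR\|_{-1}^2+C\varepsilon^{26}+C\varepsilon^{-24}\|\mathsf e\|_{-1}^2\Big)dt+dM,$$
where $M$ is a local martingale. By (6.4) and Young's inequality,
$$C\varepsilon^{-\varsigma}\omega\sqrt{\mathfrak D}\le\tfrac{c_1}4\mathfrak D+C\varepsilon^{-6\varsigma}\|R\|_{-1}^2 .$$

*Step 4: the feedback.* We have $\|R-\mathcal SP_{K_0}a\|_{-1}\lesssim K_0^{-3/2}\sqrt{\mathfrak D}$. Since $R$ has mean zero, subtracting a multiple of $\mathcal S1$ of the same size makes $\mathcal SP_{K_0}a$ mean-zero. Therefore
$$\|R\|_{-1}^2\le\|QR\|_{-1}^2+CK_0^{-3}\mathfrak D .$$
Because $\varepsilon^{-6\varsigma}\ll K_0$, the term $C\varepsilon^{-6\varsigma}\|R\|_{-1}^2$ is absorbed. We are left with $0\le\mathcal E\le C\varepsilon^{26}+M$, where $M(0)=0$. The maximal inequality gives $\mathbb P(\sup\mathcal E>\varepsilon^{24})\le C\varepsilon^2$. ∎

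## 7. Proof of the Theorem

Well-posedness of (1.2) and part (c) were proved in §2.

With probability at least $1-C\varepsilon^{\delta_0/2}$, none of the three conditions in (4.4) is reached. The first is excluded by Proposition 7, and the second by (4.5). The third is excluded by Proposition 10 and the line following (4.6). On this event $\mathsf T=T_*$.

By (3.6) and the choice of the coordinate $h$,
$$\|u_A-\chi_{\Gamma_h}\|_{L^2}\prec\sqrt\varepsilon,\qquad\|\chi_{\Gamma_h}-\chi_{\Gamma_{\bar h}}\|_{L^2}^2=4\|h-\bar h\|_{L^1(\Sigma)} .$$
Together with Propositions 7 and 10, this proves (b) with $\delta=\delta_0/8$.

For (a), let $\mathsf E=\int\frac\varepsilon2|\nabla u|^2+\frac1{4\varepsilon}(u^2-1)^2$. Itô's formula gives
$$d\mathsf E\le C(\varepsilon^{-1}+\mathsf E)\,dt+d(\text{local martingale}),\qquad\mathsf E(0)\le C.$$
Hence $\sup_{t\le1}\mathsf E\le\varepsilon^{-2}$ with probability at least $1-C\varepsilon$. On the intersection of these events, $\|u-u_A\|_{H^1}\le\varepsilon^{-2}$, and so
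$$\|u-u_A\|_{L^2}^2\lesssim\|u-u_A\|_{-1}\|u-u_A\|_{H^1}\le\varepsilon^9 .$$
This proves (a). ∎
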